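\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\TT{{\mathbb T}}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\one{{\mathbf 1}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title{Multiplicative chaos at the Dirac point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the low energy asymptotics of the integrated density of states for the two-dimensional Dirac operator in a Gaussian random vector potential, at every strength of the disorder. Up to a critical strength the exponent is the one predicted by Ludwig, Fisher, Shankar and Grinstein. Beyond it the exponent takes the ``frozen'' value predicted by Horovitz and Le Doussal and by Motrunich, Damle and Huse. We also obtain the logarithmic corrections and the existence of a limiting constant. On a large torus, the rescaled lowest eigenvalues converge in law to the reciprocal singular values of a Cauchy transform acting between two Gaussian multiplicative chaos measures. The method is a planar version of the one used by Ram\'{\i}rez and Rider at the random matrix hard edge.
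\end{abstract}

\section{Introduction}

The massless Dirac operator in a random vector potential was studied by Ludwig, Fisher, Shankar and Grinstein \cite{LFSG} in connection with the integer quantum Hall transition. It has since become a basic example of a critical disordered system, with exponents that are believed to vary continuously with the disorder; see the review \cite{EM}. Its spectrum is symmetric about zero, the Dirac point. As for a square Wishart matrix, the behavior there is a question about the smallest singular values of a non-self-adjoint operator.

Here we ask how the eigenvalues accumulate at that point. Fix a smooth radial function $\varrho\ge0$ on $\RR^2$, supported in the unit disc and of integral one, whose Fourier transform $\hat\varrho(\xi)$ is non-increasing in $|\xi|$. (Examples are given after (\ref{seed}).) On the torus $\TT_L=\RR^2/L\ZZ^2$, $L\ge4$, let $A=(A_1,A_2)$ be the centered Gaussian field with
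$$
 \EE[A_i(x)A_j(y)]=g\,\delta_{ij}\,\varrho(x-y),\qquad g>0.
$$
The Dirac operator is
\begin{equation}\label{dirac}
 D_L=\begin{bmatrix}0&Q^*\\ Q&0\end{bmatrix},\qquad
 Q=(-i\partial_1-A_1)+i(-i\partial_2-A_2).
\end{equation}
Its eigenvalues are $\pm E_1,\pm E_2,\dots$, where $E_1\le E_2\le\cdots$ are the singular values of $Q$. Put $N_L(E)=\#\{j:E_j\le E\}$. The integrated density of states $N(E)$ is the limit of $L^{-2}\EE N_L(E)$ as $L\to\infty$. We will not need its existence: everything said about $N$ holds for both the upper and the lower limit.

Without disorder $N(E)$ is a multiple of $E^2$. The field theoretic computation of \cite{LFSG} gives instead a power which depends on $g$. Chamon, Mudry and Wen \cite{CMW} then found that the zero energy wave function undergoes a freezing transition, and it was later argued that the density of states freezes as well (see also \cite{MRF}). In integrated form the prediction is the following.

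\medskip\noindent
{\bf Conjecture} (\cite{LFSG} for weak disorder; Horovitz--Le Doussal \cite{HL} and Motrunich--Damle--Huse \cite{MDH} for strong disorder). {\em The lowest level of $D_L$ is of size $L^{-z+o(1)}$, and $N(E)=E^{2/z+o(1)}$ as $E\downarrow0$, where}
\begin{equation}\label{z}
 z=\begin{cases}1+g/\pi,& g\le2\pi,\\ \sqrt{8g/\pi}-1,& g\ge2\pi.\end{cases}
\end{equation}

We know of no earlier proof of either statement for any $g>0$. We prove both in a sharper form. Set
$$
 \gamma=\sqrt{2g/\pi},\qquad
 \kappa=\begin{cases}0,&\gamma<2,\\ 1/2,&\gamma=2,\\ 3\gamma/4,&\gamma>2,\end{cases}
 \qquad a(r)=\frac{r^z}{(1+\log r)^{\kappa}}\quad(r\ge1).
$$
Thus $z=1+\gamma^2/2$ for $\gamma\le2$ and $z=2\gamma-1$ for $\gamma\ge2$. The function $a$ is increasing, and we attach to an energy $E\le1$ the length $\ell(E)$ defined by $a(\ell(E))=1/E$.

\begin{theorem}\label{dos}
For every $g>0$ there is a constant $\mathfrak c=\mathfrak c(g,\varrho)\in(0,\infty)$ such that
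$$
 \frac{\ell(E)^2}{L^2}\,N_L(E)\to\mathfrak c\quad\mbox{in }L^1(\PP)
$$
whenever $E\to0$ and $L/\ell(E)\to\infty$. In particular, as $E\downarrow0$,
\begin{equation}\label{law}
 N(E)\sim\mathfrak c\,z^{2\kappa/z}\;E^{2/z}\,\Bigl(\log\frac1E\Bigr)^{-2\kappa/z}.
\end{equation}
\end{theorem}

At the transition $g=2\pi$, for example, $N(E)$ is asymptotic to a constant times $E^{2/3}(\log 1/E)^{-1/3}$.

The second result covers the regime in which $L$ and $\ell(E)$ are comparable and individual eigenvalues are seen. Let $\mu^+$ and $\mu^-$ be the multiplicative chaos measures, formally $e^{\pm\gamma h}dx$, of a single Gaussian free field $h$ on $\TT_1$. They are subcritical, critical, or purely atomic according as $\gamma<2$, $\gamma=2$, or $\gamma>2$; the precise definition is (\ref{mu}). Let $\alpha$ be an independent centered Gaussian vector with covariance $gI$. Identifying $\RR^2$ with $\mathbb C$, introduce the Cauchy transform
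\begin{equation}\label{cauchy}
 (\mathfrak Kf)(x)=\int_{\TT_1}S_\alpha(x-y)f(y)\,\mu^-(dy),\qquad
 S_\alpha(x)=\sum_{\xi\in2\pi\ZZ^2}\frac{e^{i\xi\cdot x}}{\xi-\alpha}.
\end{equation}
The series defines a function which is smooth away from the origin, where it equals $i/(2\pi x)+O(1)$.

\begin{theorem}\label{limit}
For every $g>0$, the operator $\mathfrak K:L^2(\mu^-)\to L^2(\mu^+)$ is almost surely Hilbert--Schmidt and of infinite rank. Let $\Lambda_1\le\Lambda_2\le\cdots$ be the reciprocals of its nonzero singular values. Then for each $j$, as $L\to\infty$,
$$
 a(L)\,(E_1,\dots,E_j)\Rightarrow(\Lambda_1,\dots,\Lambda_j).
$$
Moreover $\lambda^{-2/z}\,\#\{j:\Lambda_j\le\lambda\}\to\mathfrak c$ in probability as $\lambda\to\infty$.
\end{theorem}

\noindent{\em Remark.} Rescaled to the unit torus, $A$ tends to white noise. Theorem \ref{limit} therefore gives a meaning to the spectrum of the Dirac operator with a white noise vector potential. This perturbation scales in the same way as the derivative, and the renormalization it needs is multiplicative. Note also that the Hilbert--Schmidt property is due to the disorder: it fails at $g=0$.

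\medskip
Theorem \ref{dos} is proved in Section 2, granted a lemma on the chaos measures which occupies Section 3. Section 4 contains the proof of Theorem \ref{limit}.

\subsection*{The hard edge and other earlier work}

The idea behind the proofs is that of Ram\'{\i}rez and Rider \cite{RR}. The hard edge of the $\beta$-Laguerre ensemble is formally described by a first order operator with a white noise potential. They pass to its inverse, an explicit integral operator in which the noise enters only through exponentials of a Brownian motion, and prove convergence in Hilbert--Schmidt norm. The limit is expressed by the speed and scale measures of a diffusion in a random environment.

In the plane, the factorization of Aharonov and Casher \cite{AC} again makes the inverse explicit. The Brownian motion becomes a free field, and the speed and scale measures become $\mu^\pm$. What changes is that these measures are singular and need renormalization, and that we must count singular values in infinite volume.

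Explicit inverses were also used by Kotowski and Vir\'ag \cite{KV}, for a lattice operator related to directed polymers. The picture that low levels of $D_L$ come from pairs of high and low points of the field is in \cite{MDH}. Our dyadic estimate of singular values is in the spirit of Cwikel \cite{Cw}. The convergence of one chaos measure at a time is due to Kahane \cite{Kah}, to Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV1,DRSV2}, and to Madaule, Rhodes and Vargas \cite{MRV}. The last confirmed a prediction of Carpentier and Le Doussal \cite{CL}. These theorems describe the formal zero mode, and the exponent $\kappa$ comes from them. Finally, Berestycki and Wong \cite{BW} have proved a Weyl law for the Laplacian of Liouville quantum gravity. There only one chaos measure is present, and the exponent is the classical one.

\section{Convergence of the counting function}

We write $Q^{-1}$ as an integral operator and split its kernel according to the distance between the two arguments. Only distances comparable to $\ell(E)$ will matter at energy $E$. Constants $c,C$ may change from line to line and may depend on $g$ and $\varrho$.

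\subsection*{Outline}

Decompose $A=\bar A+\nabla\omega+(\partial_2\phi,-\partial_1\phi)$, with $\bar A$ constant and $\phi$ of mean zero. Then
$$
 Q=e^{i\omega+\phi}\,Q_0\,e^{-i\omega-\phi},
$$
where $Q_0$ multiplies the Fourier mode $\xi\in(2\pi/L)\ZZ^2$ by the complex number $\xi-\bar A$. The vector $\alpha=L\bar A$ has covariance $gI$ and is independent of $\phi$. So $Q_0$ is almost surely invertible, and the numbers $1/E_j$ are the singular values of
\begin{equation}\label{K}
 K=e^{\phi}\,Q_0^{-1}\,e^{-\phi}.
\end{equation}
Adding a constant to $\phi$ does not change $K$. We have $2\phi=\gamma h_L$, where
\begin{equation}\label{hcov}
 \EE[h_L(x)h_L(y)]=\frac{2\pi}{L^2}\sum_{\xi\neq0}\frac{\hat\varrho(\xi)}{|\xi|^2}\,e^{i\xi\cdot(x-y)}.
\end{equation}

Both the field and the operator are split into scales by the function
\begin{equation}\label{seed}
 k(x)=\int_{|y|>|x|}\varrho(y)\,dy .
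\end{equation}
It satisfies $\nabla k=-2\pi x\varrho$, and hence $\hat k(\xi)=-2\pi\hat\varrho'(|\xi|)/|\xi|\ge0$. So $k$ is a smooth covariance, supported in the unit disc, with $0\le k\le k(0)=1$. Conversely, $k=\psi*\psi$ produces an admissible $\varrho$ whenever $\psi$ is a smooth, radially decreasing bump supported in $\{|x|\le1/2\}$ with $\int\psi^2=1$.

On the plane, or on a torus of side at least $4$, let $X_t(x)$ be the centered Gaussian field with
$$
 \EE[X_s(x)X_t(y)]=\int_0^{s\wedge t}k(e^u(x-y))\,du .
$$
The field $X_{\log r}(\cdot/r)$ has spectral density $\int_1^rs\hat k(s\xi)\,ds=2\pi(\hat\varrho(\xi)-\hat\varrho(r\xi))/|\xi|^2$. Comparing with (\ref{hcov}), we find for $1\le r\le L/4$ that
\begin{equation}\label{split}
 h_L(r\,\cdot)\overset{\rm law}{=}X_{\log r}+Y\quad\mbox{on }\TT_{L/r},\mbox{ modulo additive constants,}
\end{equation}
where $Y$ is an independent copy of $h_{L/r}$. Three simple facts about these fields will be needed.

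\begin{itemize}
\item[(F1)] The oscillation of $h_L$ on a set of bounded diameter has Gaussian tails, uniformly in $L$. So does that of $X_s$ on a set of diameter $O(e^{-s})$, uniformly in $s$. Indeed, the derivatives of each positive order of $h_L$ and of $X_s(e^{-s}\cdot)$ have bounded variances, and Sobolev's inequality applies.

\item[(F2)] The variance of $h_L(x)-h_L(y)$ is at most $C\log(2+|x-y|)$. This follows from (\ref{split}), with $r$ comparable to $1+|x-y|$, and (F1).

\item[(F3)] As $L\to\infty$, $h_L-h_L(0)$ converges in law, locally uniformly. The increments of $h_L$ near two points whose distance tends to infinity are asymptotically independent. To see this, cut the series for the covariance of $\nabla h_L$ smoothly at $|\xi|\approx\eps$. The low modes contribute $O(\eps^2)$, and the rest is the periodization of a Schwartz function. Tightness follows from the derivative bounds in (F1).
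\end{itemize}

Define the measures
\begin{equation}\label{M}
 M_t^\pm(dx)=\frac{e^t}{a(e^t)}\,e^{\pm\gamma X_t(x)}\,dx,
\end{equation}
and put $q=2$ if $\gamma<2$ and $q=7/(5\gamma)$ if $\gamma\ge2$. In either case
$$
 q\le2\quad\mbox{and}\quad zq>2 .
$$
The probabilistic input is the following.

\begin{lemma}\label{chaos}
{\rm(i)} If $U$ is covered by a bounded number of unit squares, then $\EE[M_t^\pm(U)^{q\wedge1}]$ and $\EE[(M_t^+(U)M_t^-(U))^{q/2}]$ are bounded, uniformly in $t$ and in the torus.

{\rm(ii)} On a fixed torus the pair $(M_t^+,M_t^-)$ converges in law, for the weak topology, to a pair $(M^+,M^-)$. Almost surely $M^\pm$ charge every open set, and give no mass to a given line segment.
\end{lemma}

Since $X$ has range one, its law on a square is the same in the plane and in every large enough torus. So (ii) also gives convergence of the restrictions to a fixed square.

Turn to the operator. For $0\le r<r'\le\infty$, let $K_{r,r'}$ be obtained from (\ref{K}) by replacing $Q_0^{-1}$ with the multiplier
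$$
 \frac{\hat\varrho(r(\xi-\bar A))-\hat\varrho(r'(\xi-\bar A))}{\xi-\bar A}.
$$
These operators add over adjacent intervals, and $K=K_{0,\infty}$. In the plane, the multiplier $1/\xi$ is convolution with $i/(2\pi x)$. The average of $1/(x-y)$ over the circle $|y|=s$ is $\one_{\{|x|>s\}}/x$. Therefore, when $r'\le L/4$, the kernel of $K_{r,r'}$ is
\begin{equation}\label{kernel}
 \frac{i}{2\pi}\,e^{\phi(x)-\phi(y)}\,e^{i\bar A\cdot(x-y)}\,
 \frac{k((x-y)/r')-k((x-y)/r)}{x-y}.
\end{equation}
It vanishes for $|x-y|\ge r'$. The last fraction is smooth if $r>0$, and its second term is absent if $r=0$. Within a square of $\TT_L$, the phase $e^{i\bar A\cdot(x-y)}$ is a product of unimodular functions of $x$ and of $y$, and so does not affect singular values.

Write $\|T\|_p$ for the $\ell^p$ (quasi-)norm of the singular values of $T$, and set
$$
 w_r(U)=\frac1r\Bigl(\int_Ue^{2\phi}\int_Ue^{-2\phi}\Bigr)^{1/2}.
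$$

\begin{lemma}\label{block}
Fix $b>0$ and a smooth function $F$ on $\RR^2$. Let $1\le r\le L/4$, let $U$ be a square of side at most $br\wedge L$, and let $U',U''\subset U$ be measurable. If $T$ has kernel
$$
 \one_{U'}(x)\,e^{\phi(x)-\phi(y)}\,r^{-1}F((x-y)/r)\,\one_{U''}(y),
$$
then $\|T\|_p\le C_{p,b,F}\,w_r(U)$ for every $p>0$. Also, $\EE[w_r(U)^p]\le C_b\,a(r)^p$ for $0<p\le q$.
\end{lemma}

Given a length $\ell\ge1$, we count singular values in the normalization
$$
 \nu(T,\tau)=\frac{\ell^2}{L^2}\,\#\{\mbox{singular values of $T$ larger than }\tau a(\ell)\}.
$$
Ky Fan's inequality \cite[Chapter 1]{Simon} says that
\begin{equation}\label{fan}
 \nu(T+T',\tau+\tau')\le\nu(T,\tau)+\nu(T',\tau').
\end{equation}
Let $R$ be a power of two and $H\ge R$ an integer. Lay down a grid of $\lfloor L/(H\ell)\rfloor^2$ disjoint squares $B$ of side $H\ell$, and put
$$
 T_B=\one_B\,K_{\ell/R,R\ell}\,\one_B,\qquad K'=\sum_BT_B .
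$$
The next lemma allows us to replace $K$ by the block diagonal operator $K'$.

\begin{lemma}\label{trunc}
There is $\delta>0$ such that, for all $\tau,\eps>0$, if $R\le\ell$ and $H\ell\le L/8$, then
\begin{align}
 \EE\,\nu(K_{0,\ell/R},\tau)&\le C_\tau R^{-\delta},\label{short}\\
 \EE\,\nu(K_{R\ell,\infty},\tau)&\le C_{\tau,\eps}R^{-2+\eps},\label{long}\\
 \EE\,\nu(K_{\ell/R,R\ell}-K',\tau)&\le C_{\tau,R}\,(H^{-1}+H\ell/L).\label{cut}
\end{align}
\end{lemma}

Last, an operator on $L^2(dx)$ with kernel $e^{\phi(x)}F(x,y)e^{-\phi(y)}$ has the same singular values as the operator with kernel $F$ from $L^2(e^{-2\phi}dx)$ to $L^2(e^{2\phi}dx)$. In this form we can pass to the limit.

\begin{lemma}\label{cont}
Let $F$ be a continuous kernel on a compact metric space. Each singular value of $F:L^2(m^-)\to L^2(m^+)$ is a weakly continuous function of the finite measures $(m^+,m^-)$.
\end{lemma}

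\begin{proof}
If $F$ is a finite sum of products $f_i(x)f_i'(y)$ of continuous functions, the nonzero squared singular values are the nonzero eigenvalues of a product of two Gram matrices. Their entries are weakly continuous. Such kernels are uniformly dense, and the operator norm is at most $\|F\|_\infty(m^+(1)m^-(1))^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dos}]
All limits are taken as $\ell\to\infty$ and $L/\ell\to\infty$, and (\ref{split}) is used with $r=\ell$ and $t=\log\ell$.

{\em Existence of the limit.} Fix $\eps\in(0,1)$. By Lemma \ref{trunc} and (\ref{fan}), we can choose $R$ and then $H$ so that
$$
 \limsup\EE\,\nu(K-K',\eps)\le\eps .
$$
Let $\Phi$ be continuous and non-decreasing, equal to $0$ on $[0,1+\eps]$ and to $1$ on $[1+2\eps,\infty)$. Put
$$
 Z_B=\tr\Phi(|T_B|/a(\ell)),\qquad Z=\frac{\ell^2}{L^2}\sum_BZ_B .
$$
By (\ref{fan}),
\begin{equation}\label{sandwich}
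 \nu(K,1+3\eps)-\nu(K-K',\eps)\le Z\le\nu(K,1)+\nu(K-K',\eps).
\end{equation}

We claim that $Z$ converges in $L^2$ to a constant $c_\eps$. After rescaling, $T_B/a(\ell)$ has the singular values of the fixed smooth kernel
$$
 \frac{i}{2\pi}\,\frac{k((x-y)/R)-k(R(x-y))}{x-y},
$$
acting from $L^2(e^{-\gamma Y}M_t^-)$ to $L^2(e^{\gamma Y}M_t^+)$ on a square of side $H$. Here $Y$ may be normalized to vanish at a corner of that square. By Lemma \ref{cont}, $Z_B$ is a continuous function of the two measures; the number of nonzero terms in the trace is locally bounded, through the Hilbert--Schmidt norm. Lemma \ref{chaos}(ii) and (F3) now show that $Z_B$ converges in law.

If the distance from $B$ to $B'$, divided by $\ell$, tends to infinity, then $Z_B$ and $Z_{B'}$ become independent. This is because $X$ has range one and $Y$ obeys (F3). Further, Lemma \ref{block} with $p=q/4$ gives $Z_B\le C(w_\ell(B)/a(\ell))^{q/4}$, so the $Z_B$ have bounded fourth moments. Hence their common mean converges, and the covariances of distant pairs tend to zero. The number of squares tends to infinity, and the claim follows.

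Now let $E$ be given and $\ell=\ell(E)$. Use the right inequality in (\ref{sandwich}) at the length $\ell$. Use the left one at the length $\ell'$ for which $(1+4\eps)a(\ell')=1/E$, noting that $\ell/\ell'\to(1+4\eps)^{1/z}$. We obtain
$$
 c_\eps-e_1\le\frac{\ell^2}{L^2}N_L(E)\le(1+4\eps)^{2/z}c_\eps+e_2,
 \qquad\limsup\EE|e_i|\le C\eps .
$$
The middle term has bounded mean, by (\ref{short}) and (\ref{long}) with $R=1$. So the $c_\eps$ are bounded, and any limit point $\mathfrak c$ of $c_\eps$ as $\eps\downarrow0$ is the $L^1$ limit of the middle term.

{\em Positivity.} What we have proved implies $\limsup\EE\,\nu(K,\tau)\le\mathfrak c\,\tau^{-2/z}$. It is thus enough to bound $\EE\,\nu(K,\tau)$ from below for one $\tau>0$.

Let $J$ be large, and let $R\in[J,J^2]$ be a power of two, to be chosen. Take a grid of $\lfloor L/(J\ell)\rfloor^2$ points $x_i$ with spacing $J\ell$. Put $B_i^-=x_i+[0,\ell]^2$ and $B_i^+=B_i^-+(10\ell,0)$. Let $u_i^\pm$ be the unit vector proportional to $\one_{B_i^\pm}e^{\pm\phi}e^{i\bar A\cdot(x-x_i)}$, so that each of the families $(u_i^+)$ and $(u_i^-)$ is orthonormal. Define
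$$
 G_{ij}=\frac{\langle u_i^+,K_{0,R\ell}\,u_j^-\rangle}{a(\ell)},\qquad
 m_{ij}=\frac{1}{\ell a(\ell)}\Bigl(\int_{B_i^+}e^{2\phi}\int_{B_j^-}e^{-2\phi}\Bigr)^{1/2}.
$$

On $B_i^+\times B_i^-$ the real part of $k((x-y)/(R\ell))/(x-y)$ is at least $c/\ell$. So $|G_{ii}|\ge c\,m_{ii}$. By Lemma \ref{chaos}(ii) and (F1), there is $c_0>0$, independent of $J$ and $R$, such that
$$
 \PP(|G_{ii}|\ge c_0)\ge3/4\quad\mbox{for large }\ell .
$$

For $i\ne j$ we have $|G_{ij}|\le Cm_{ij}/J$, and $G_{ij}=0$ unless $|x_i-x_j|\le2R\ell$. In the latter case (\ref{split}) bounds $m_{ij}^2$ by a product of four factors. Two are the $M_t^+$ and $M_t^-$ masses of unit squares. The third is the exponential of $\gamma$ times two local oscillations of $Y$. The fourth is the exponential of a centered Gaussian variable of variance at most $C\log J$, by (F2). Apply Lemma \ref{chaos}(i), (F1) and the Gaussian tail bound to the events that one of these factors exceeds $J^{1/4}$. This gives
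$$
 \PP(m_{ij}>J^{1/2})\le CJ^{-\theta}
$$
for some $\theta\in(0,1/2)$ which does not depend on $J$ or $R$.

Choose $R$ within a factor two of $J^{1+\theta/4}$. Each row and column of $G$ then has at most $CJ^{\theta/2}$ entries which can be nonzero. Call $i$ good if $|G_{ii}|\ge c_0$ and $\sum_{j\ne i}(|G_{ij}|+|G_{ji}|)\le c_0/3$. Outside an event of probability $CJ^{-\theta/2}$, this sum is at most $CJ^{(\theta-1)/2}$. So for large $J$ each index is good with probability at least $1/2$.

By Schur's test, all singular values of the restriction of $G$ to the good indices exceed $c_0/2$. This matrix is a compression of $K_{0,R\ell}/a(\ell)$, whence $\EE\,\nu(K_{0,R\ell},c_0/2)\ge cJ^{-2}$. Then (\ref{fan}) and (\ref{long}) give
$$
 \liminf\EE\,\nu(K,c_0/4)\ge cJ^{-2}-C_\eps J^{-(2-\eps)(1+\theta/4)} .
$$
This is positive if $\eps$ is small and then $J$ is large. Therefore $\mathfrak c>0$.

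Formula (\ref{law}) follows on letting $L\to\infty$ first, since $\ell(E)^z\sim E^{-1}(z^{-1}\log 1/E)^\kappa$.
\end{proof}

\subsection*{Estimates}

\begin{proof}[Proof of Lemma \ref{block}]
On $[-b,b]^2$ the function $F$ agrees with a smooth periodic function, so there $F(x)=\sum_{n\in\ZZ^2}F_ne^{icn\cdot x}$ with rapidly decreasing coefficients. The $n$-th term contributes to $T$ an operator of rank at most one and of norm at most $|F_n|w_r(U)$. Subtracting the terms with $|n|\le m$ shows that the singular value of index $Cm^2$ is at most $w_r(U)\sum_{|n|>m}|F_n|$. This decays faster than any power of $m$, which proves the first claim.

By (\ref{split}) and (\ref{M}), with $t=\log r$, the ratio $w_r(U)/a(r)$ has the law of a variable bounded by
$$
 \exp\Bigl(\frac\gamma2\osc_{U/r}Y\Bigr)\bigl(M_t^+(U/r)\,M_t^-(U/r)\bigr)^{1/2}.
$$
The two factors are independent. Now use (F1) and Lemma \ref{chaos}(i).
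\end{proof}

\begin{proof}[Proof of Lemma \ref{trunc}]
If the sets $V$ partition the torus, then $T^*T=\sum_V(\one_VT)^*(\one_VT)$. For $p\le2$ the function $\tr(\cdot)^{p/2}$ is subadditive on non-negative operators \cite{McC}, so
\begin{equation}\label{subadd}
 \|T\|_p^p\le\sum_V\|\one_VT\|_p^p .
\end{equation}
Apply this to $K_{r,2r}$, with squares $V$ of side between $r/2$ and $r$. By (\ref{kernel}), each piece is of the form in Lemma \ref{block}, up to the phase, with $b=5$ and a fixed $F$. Thus
\begin{equation}\label{onescale}
 \EE\|K_{r,2r}\|_p^p\le C_p\,(L/r)^2a(r)^p,\qquad 1\le r\le L/8,\quad 0<p\le q .
\end{equation}
By Chebyshev's inequality,
\begin{equation}\label{onecount}
 \EE\,\nu(K_{r,2r},\tau)\le C_p\,\tau^{-p}\,(\ell/r)^2\,(a(r)/a(\ell))^p .
\end{equation}

Distances of order one need a separate bound. For $r_0\le2$, write $\|K_{0,r_0}\|_4^4$ as a fourfold integral of the kernel (\ref{kernel}). The expectation of the exponential factors is bounded, by (F1). With $f(x)=|x|^{-1}\one_{\{|x|\le2\}}$, which lies in $L^{4/3}$, Young's inequality gives
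\begin{equation}\label{uv}
 \EE\|K_{0,r_0}\|_4^4\le CL^2\|f*f\|_{L^2}^2\le CL^2 .
\end{equation}

For (\ref{short}), write $K_{0,\ell/R}$ as $K_{0,r_0}$, with $r_0\in[1,2)$, plus the operators $K_{r,2r}$ with $r=2^{-j}\ell\ge1$ and $2^j>R$. At these scales
\begin{equation}\label{regular}
 a(2^{-j}\ell)/a(\ell)\le(1+j)^\kappa\,2^{-zj}.
\end{equation}
In (\ref{fan}), give the threshold $\tau/2$ to $K_{0,r_0}$ and $\tau/(4(1+j)^2)$ to the $j$-th term. Then (\ref{uv}), and (\ref{onecount}) with $p=q$, yield
$$
 \EE\,\nu(K_{0,\ell/R},\tau)\le C_\tau\frac{\ell^2}{a(\ell)^4}
 +C_\tau\sum_{2^j>R}(1+j)^{(2+\kappa)q}\,2^{-(zq-2)j}.
$$
Since $a(\ell)\ge c\ell\ge cR$ and $zq>2$, this proves (\ref{short}).

For (\ref{long}), write $K_{R\ell,\infty}$ as the sum of the $K_{r,2r}$ with $r=2^j\ell\in[R\ell,L/8]$ and a last term $K_{r_*,\infty}$, where $L/8<r_*\le L/4$. The last term is a sum over Fourier modes of operators of rank one. Set aside the mode closest to $\bar A$, which changes $\nu$ by at most $(\ell/L)^2\le R^{-2}$. Every other mode has $|\xi-\bar A|\ge\pi/L$, and so has norm at most $C_m(L|\xi-\bar A|)^{-m}w_{r_*}(\TT_L)$ for every $m$. As in Lemma \ref{block}, their sum obeys the bounds (\ref{onescale}) and (\ref{onecount}) with $r=r_*$. Using $a(2^j\ell)/a(\ell)\le2^{zj}$ and the same thresholds as before, we find
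$$
 \EE\,\nu(K_{R\ell,\infty},\tau)\le R^{-2}+C_{\tau,p}\sum_{2^j\ge R}(1+j)^{2p}\,2^{-(2-zp)j}.
$$
This time we take $p$ small, and (\ref{long}) follows.

For (\ref{cut}), divide each $B$ into squares $V$ of side $\ell$, and the uncovered part of the torus into rectangles $V$ of sides at most $\ell$. The operator $\one_V(K_{\ell/R,R\ell}-K')$ vanishes unless $V$ is uncovered or lies within $R\ell$ of the boundary of its square. There are at most $C(R/H+H\ell/L)(L/\ell)^2$ such $V$. For each of them Lemma \ref{block} applies, with $r=\ell$ and with $b$ and $F$ depending only on $R$. Now use (\ref{subadd}) with $p=q$ and Chebyshev's inequality.
\end{proof}

\section{The two chaos measures}

We start from the known results for one measure in the plane. They are stated in the normalization (\ref{M}), for a smooth, non-negative, compactly supported covariance $k$ with $k(0)=1$.

\begin{proposition}[\cite{Kah,DRSV1,DRSV2,MRV}]\label{known}
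As $t\to\infty$, $M_t^+$ converges vaguely to a locally finite measure $M^+$ which almost surely charges every open set. For $\gamma\le2$ the convergence is in probability. For $\gamma>2$ it is in law, and
$$
 \EE\,e^{-M^+(f)}=\EE\,e^{-c_\gamma\mathcal M^+(f^{2/\gamma})}
$$
for continuous $f\ge0$ of compact support. Here $c_\gamma>0$, and $\mathcal M^+$ is the limit at $\gamma=2$.
\end{proposition}

The same is true of $M_t^-$, with a critical measure $\mathcal M^-$. Lemma \ref{chaos} asks in addition for moments and for joint convergence. For $\gamma\ge2$ both will come from scaling. In the plane, $(X_{s+t}-X_s)(e^{-s}\cdot)$ is a copy of $X_t$ which is independent of $X_s$. If $\widetilde M_t^\pm$ are its measures, then for $\gamma\ge2$
\begin{equation}\label{star}
 M_{s+t}^\pm(f)=\Bigl(\frac{1+s+t}{1+t}\Bigr)^{\kappa}e^{-2\gamma s}\,
 \widetilde M_t^\pm\bigl((fe^{\pm\gamma X_s})(e^{-s}\cdot)\bigr).
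\end{equation}

\begin{proof}[Proof of Lemma \ref{chaos}(i)]
For $\gamma<2$ we have $\EE M_t^\pm(U)=|U|$ and, since $k\ge0$,
$$
 \EE[M_t^+(U)M_t^-(U)]=\int_U\int_Ue^{-\gamma^2\EE[X_t(x)X_t(y)]}\,dx\,dy\le|U|^2 .
$$
For $\gamma\ge2$ it suffices, by Cauchy--Schwarz, to bound the $q$-th moment of $W_t=M_t^+([0,1]^2)$ in the plane. Such bounds are familiar in the theory of chaos (for $\gamma=2$ see \cite{DRSV2}). We derive the one we need from the tightness of $(W_t)_{t\ge0}$, which Proposition \ref{known} provides.

For large $s$, place in $[0,1]^2$ a grid of $n\asymp e^{2s}$ squares $V_i$, of side $e^{-s}$ and at distance at least $e^{-s}$ from one another. Let $v_i$ be their centers. Put $\eta=1/100$, and call $V_i$ high if $X_s\ge(1-2\eta)s$ throughout $V_i$.

The variable $n^{-1}\sum_ie^{X_s(v_i)-s/2}$ has mean one. Its second moment is bounded, because the covariance of $X_s$ at distance $d$ is at most $s\wedge\log^+(1/d)$. So it exceeds $1/2$ with probability bounded below. The terms with $|X_s(v_i)-s|>\eta s$ have total mean tending to zero. Each other term is at most $n^{-1}e^{(1/2+\eta)s}$. By (F1), with probability tending to one $X_s$ oscillates by less than $\eta s$ on every $V_i$. We conclude that, with probability at least some $c_1>0$, there are at least
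$$
 m=c\,e^{(3/2-\eta)s}
$$
high squares.

Choose $b$ with $\PP(W_t\ge b)\le c_1/2$ for all $t$. The variables $\widetilde M_t^+(e^sV_i)$ are independent copies of $W_t$, and are independent of $X_s$. By (\ref{star}), if one of them belongs to a high square and is at least $be^{\gamma(1+2\eta)s}$, then $W_{s+t}\ge b$. Writing $\pi_s=\PP(W_t\ge be^{\gamma(1+2\eta)s})$, we get
$$
 c_1\bigl(1-(1-\pi_s)^m\bigr)\le c_1/2 .
$$
Hence $\pi_s\le1/m$, for all $t$ and all large $s$. Since $(3/2-\eta)/(1+2\eta)>7/5=\gamma q$, the $q$-th moments of $W_t$ are bounded.
\end{proof}

\begin{proof}[Proof of Lemma \ref{chaos}(ii)]
For $\gamma\le2$, each measure converges in probability on every unit square, hence on the torus, and so the pair converges.

Let $\gamma>2$. The point is that $M_t^+$ and $M_t^-$ live on separate regions, which are already determined by $X_s$ for large $s$. Let $\zeta$ be a continuous function with values in $[0,1]$ which vanishes within $e^{-s}$ of the two coordinate circles of the torus, and equals one beyond distance $2e^{-s}$ from them. Set
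$$
 \chi_\pm(x)=\zeta(x)\Bigl[1\wedge\Bigl(\min_{|y-x|\le e^{-s}}\pm X_s(y)\Bigr)^+\Bigr].
$$
The supports of $\chi_+$ and $\chi_-$ are at distance at least $2e^{-s}$ from each other.

Tile the torus by $O(e^{2s})$ squares $V$ of side at most $e^{-s}$. The function $\zeta$ differs from one on $O(e^s)$ of them. For each of these, $\EE\exp(\gamma q\sup_VX_s)\le Ce^s$, by (F1), H\"older's inequality and $(\gamma q)^2/2<1$. On any other square where $\chi_+\not\equiv1$, the supremum of $X_s$ is at most one plus its oscillation on a set of diameter $O(e^{-s})$. By (\ref{star}), part (i) and the subadditivity of $x\mapsto x^q$,
\begin{equation}\label{offchi}
 \limsup_{t\to\infty}\EE\bigl[M_t^\pm(1-\chi_\pm)^q\bigr]\le Ce^{-2\gamma qs}e^{2s}=Ce^{-4s/5}.
\end{equation}
This estimate is valid at $\gamma=2$ as well. So $\mathcal M^\pm(1-\chi_\pm)\to0$ in probability as $s\to\infty$.

Fix continuous $f_\pm\ge0$ and condition on $X_s$. The fields $X_t-X_s$, $t\ge s$, have range $e^{-s}$. Their restrictions to the two supports are therefore independent, and thanks to $\zeta$ each has the same law as in the plane. Apply Proposition \ref{known} to the right side of (\ref{star}), and then use the $t\to\infty$ limit of (\ref{star}) at $\gamma=2$. The result is
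$$
 \lim_{t\to\infty}\EE\bigl[e^{-M_t^\pm(f_\pm\chi_\pm)}\,\big|\,X_s\bigr]
 =\EE\bigl[e^{-c_\gamma\mathcal M^\pm((f_\pm\chi_\pm)^{2/\gamma})}\,\big|\,X_s\bigr].
$$
Multiply the two identities, use conditional independence on both sides, and take expectations. Then let $s\to\infty$, removing $\chi_\pm$ by (\ref{offchi}). We arrive at
\begin{equation}\label{joint}
 \lim_{t\to\infty}\EE\,e^{-M_t^+(f_+)-M_t^-(f_-)}
 =\EE\exp\bigl\{-c_\gamma\mathcal M^+(f_+^{2/\gamma})-c_\gamma\mathcal M^-(f_-^{2/\gamma})\bigr\}.
\end{equation}
This is joint convergence in law. Given $(\mathcal M^+,\mathcal M^-)$, the limits are independent, purely atomic, stable random measures of index $2/\gamma$.

In all cases the limits charge open sets, by Proposition \ref{known}. At most countably many disjoint translates of a segment can carry mass, and the laws are translation invariant. So a given segment carries none, almost surely.
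\end{proof}

\section{The limiting operator}

Let $(M^+,M^-)$ be the limit in Lemma \ref{chaos} on $\TT_4$, and let $Y$ be an independent copy of $h_4$. The measures in Theorem \ref{limit} are
\begin{equation}\label{mu}
 \mu^\pm=\mbox{ the image of }4^{-(z+1)}e^{\pm\gamma Y}M^\pm\mbox{ under }x\mapsto x/4 .
\end{equation}
The field $X_\infty+Y$ has spectral density $2\pi/|\xi|^2$ for $\xi\ne0$. It is thus the Gaussian free field, up to an additive constant which has no effect on the singular values of $\mathfrak K$.

\begin{proof}[Proof of Theorem \ref{limit}]
Let $\mu_L^\pm$ be the image of $(La(L))^{-1}e^{\pm2\phi}dx$ under $x\mapsto x/L$. Then $K/a(L)$ has the singular values of the kernel $S_\alpha(x-y)$, acting from $L^2(\mu_L^-)$ to $L^2(\mu_L^+)$. We are free to add a constant to $\phi$, so we may use (\ref{split}) with $r=L/4$. Since $ra(r)/(La(L))\to4^{-(z+1)}$, Lemma \ref{chaos} gives
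$$
 (\mu_L^+,\mu_L^-)\Rightarrow(\mu^+,\mu^-).
$$

For $j\ge3$ put $r=2^{-j}L$. The set $\{|x-y|<r\}$ in $\TT_L^2$ is covered by $4^j$ sets $U\times U$, with $U$ a square of side $3r$. Hence
$$
 4^j\,(\mu_L^+\otimes\mu_L^-)\{|x-y|<2^{-j}\}\le a(L)^{-2}\sum_Uw_r(U)^2 .
$$
Raise this to the power $q/2\le1$ and use Lemma \ref{block}. The mass of an open set is weakly lower semicontinuous, so Fatou's lemma gives
$$
 \EE\Bigl[\bigl(4^j(\mu^+\otimes\mu^-)\{|x-y|<2^{-j}\}\bigr)^{q/2}\Bigr]\le C\,2^{-(zq-2)j}.
$$
Summing over $j$, we find that almost surely
\begin{equation}\label{HS}
 \iint\frac{\mu^+(dx)\,\mu^-(dy)}{|x-y|^2}<\infty .
\end{equation}
In particular the diagonal has no mass, and $\mathfrak K$ is Hilbert--Schmidt.

Next let $\eps=2^{-m}$ with $m\ge3$, and write $K=K_{0,\eps L}+K_{\eps L,\infty}$. The second term, divided by $a(L)$, corresponds to a smooth kernel $S_{\alpha,\eps}$ which does not depend on $L$. Condition on $\alpha$ and apply Lemma \ref{cont}. Its singular values then converge jointly in law to those of the operator $\mathfrak K_\eps:L^2(\mu^-)\to L^2(\mu^+)$ with that kernel. By (\ref{kernel}),
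$$
 |S_\alpha(x)-S_{\alpha,\eps}(x)|\le|x|^{-1}\one_{\{|x|\le\eps\}},
$$
so (\ref{HS}) shows that $\mathfrak K_\eps\to\mathfrak K$ in Hilbert--Schmidt norm as $\eps\to0$.

The first term is $K_{0,r_0}$, with $r_0\in[1,2)$, plus the operators $K_{r,2r}$ with $r=2^{-j}L\ge1$ and $j>m$. By (\ref{uv}), $\|K_{0,r_0}\|$ is $O(L^{1/2})$ in probability, which is $o(a(L))$. By (\ref{onescale}) and (\ref{regular}), the $q$-th moment of $\|K_{r,2r}\|/a(L)$ is at most $C2^{-\delta j}$ for some $\delta>0$. Therefore $\|K_{0,\eps L}\|/a(L)\to0$ in probability as $L\to\infty$ and then $\eps\to0$. Singular values are $1$-Lipschitz in the operator norm. It follows that any finite number of the largest singular values of $K/a(L)$ converge in law to those of $\mathfrak K$.

For the counting statement, take $E=\lambda/a(L)$, so that $L/\ell(E)\to\lambda^{1/z}$. Along a sequence $L\to\infty$, choose a Skorohod coupling in which all the singular values converge almost surely. Then
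$$
 \#\{j:\Lambda_j<\lambda\}\le\liminf N_L(E)\le\limsup N_L(E)\le\#\{j:\Lambda_j\le\lambda\}.
$$
On the other hand, Theorem \ref{dos} implies
$$
 \lim_{\lambda\to\infty}\limsup_{L\to\infty}\EE\bigl|\lambda^{-2/z}N_L(\lambda/a(L))-\mathfrak c\bigr|=0 .
$$
Using these two displays at $\lambda$ and at $\lambda+1$ gives $\lambda^{-2/z}\#\{j:\Lambda_j\le\lambda\}\to\mathfrak c$ in probability. Since $\mathfrak c>0$, the operator $\mathfrak K$ has infinite rank almost surely. We may then take reciprocals in the convergence of singular values, and the proof is complete.
\end{proof}

\end{document}
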